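\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{as}{Assumption}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Ent}{\mathrm{Ent}}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{The exact number of measurements for stable recovery in the non-uniform sparse model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, to leading order, how many linear measurements are needed for stable sparse recovery when both the matrix and the decoder may be chosen freely. Suppose that index $i$ belongs to the significant part of the signal with a small probability $p_i$, independently of the other indices, and that the entries are otherwise arbitrary. To achieve, with high probability, a Euclidean error at most $C$ times the norm of the remaining part,
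\[
 m=\frac{2+o(1)}{\beta}\sum_i p_i\log\frac1{p_i},\qquad\text{where}\quad \frac{e^\beta-1}{\beta}=C^2,
\]
measurements are necessary and sufficient. Equal probabilities give the sharp constant in the classical $\ell_2/\ell_2$ recovery problem for every $C>1$. The bound is attained by iterative thresholding on a Gaussian matrix with randomly weighted columns. No decoder attains it on a matrix with i.i.d.\ Gaussian entries. At linear sparsity, we show that random column weights allow a bounded number of weighted $\ell_1$-minimizations to reach the information-theoretic threshold, with no knowledge of the amplitudes.
\end{abstract}

\section{Introduction}
In compressed sensing, a signal $x\in\R^n$ is reconstructed from $m<n$ linear measurements $y=Ax$. If $x$ has $k\ll n$ non-zero entries and $A$ is Gaussian, $\ell_1$-minimization succeeds once $m$ exceeds about $2k\log(n/k)$ \cite{CT,DT}. Signals met in practice are only approximately sparse. The standard requirement for them is the $\ell_2/\ell_2$ guarantee: for each $x$, with high probability over $A$, the estimate $\hat x$ should satisfy
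\begin{equation}\label{eq:l2l2}
 \|\hat x-x\|_2\le C\min_{|S|\le k}\|x_{S^c}\|_2 .
\end{equation}
For fixed $C$, the number of measurements required is of order $k\log(n/k)$ \cite{DIPW,GLPS,PW11}. The dependence on $C$ is known up to constant factors as $C\to1$ \cite{GLPS,PW11}, and nearly so for large $C$ \cite{PW12}. To our knowledge, the leading constant has not been determined for any value of $C$.

Often some indices are known to be more likely than others to carry a large entry. Khajehnejad et al.\ \cite{KXAH} analyzed weighted $\ell_1$-minimization when the indices fall into a fixed number of classes. Misra and Parrilo \cite{MP} allowed the probabilities $p_i$ to follow a general shape function. They gave a sufficient condition for exact recovery and a rule for choosing the weights. Thresholds of this kind can now be computed sharply through the statistical dimension \cite{ALMT,DJRV}, and information-theoretic bounds for support recovery with prior information appear in \cite{SED}. These works take the matrix to be i.i.d.\ Gaussian. They leave open how many measurements the prior itself demands, and whether an efficient method can work with that number.

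We answer both questions for sparse priors. Put $\ell_i=\log(1/p_i)$ and
\[
 k=\sum_i p_i,\qquad H=\sum_i p_i\ell_i,\qquad V=\sum_i p_i\ell_i^2 .
\]
The probabilities may depend on $n$ in any way that meets the following conditions.
\begin{as}\label{as:p}
As $n\to\infty$, (a) $\max_i p_i\to0$, and (b) $V=o(H^2)$.
\end{as}
Under (a), $H$ is asymptotic to the entropy of the support. Condition (b) makes the information content of the support concentrate. Both hold if $p_i=\delta_np(i/n)$, where $p(\cdot)$ is a bounded, piecewise continuous shape function with positive integral, $\delta_n\to0$ and $n\delta_n\to\infty$.

Our main result is that approximation factor $C$ costs $(2+o(1))H/\beta$ measurements, where $(e^\beta-1)/\beta=C^2$. The optimal scheme uses two sets of weights. Deterministic weights $\sqrt{\ell_i}$ in the decoder express the prior. Random weights on the columns of the matrix spread out the unknown amplitudes, so that they can be decoded from the largest downwards. For the lower bound, we observe that a stable scheme must work at all noise levels at once, and we turn it into a code for a Gaussian broadcast channel.

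Several ingredients come from earlier work. Price and Woodruff \cite{PW11,PW12} derived lower bounds for (\ref{eq:l2l2}) from the capacity of a single Gaussian channel. We use Bergmans' broadcast converse \cite{Berg}, together with reverse hypercontractivity \cite{Bor}, whose use in coding converses was developed in \cite{LvHV}. Unequal powers with successive decoding are known from sparse superposition codes \cite{JB} and from support detection \cite{FRG}, where the designer controls the amplitudes. Here the amplitudes are arbitrary, and one distribution of weights must serve all of them. Our decoder is a form of iterative hard thresholding \cite{BD} with decreasing thresholds, as in \cite{Nda}.

We also consider the regime of \cite{MP}, in which $k$ is proportional to $n$. There, about $k$ measurements suffice in principle \cite{WV}. Spatial coupling attains this limit efficiently when the entries follow a known distribution \cite{KMSSZ,DJM}. We attain it for arbitrary entries by a bounded number of weighted $\ell_1$-minimizations.

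Section \ref{sec:form} states the results. Section \ref{sec:upper} constructs and analyzes the optimal scheme, and Section \ref{sec:lower} proves the lower bound and completes the proof of the main theorem. Section \ref{sec:linear} treats linear sparsity. Section \ref{sec:num} compares the optimum with what i.i.d.\ Gaussian matrices allow, and Section \ref{sec:concl} concludes.

\section{Problem Formulation}\label{sec:form}
\subsection{Notation and parameters}
Logarithms are natural and $\|\cdot\|$ is the Euclidean norm. The vector $x_U$ agrees with $x$ on the set $U$ and vanishes elsewhere, and $G_U$ consists of the columns of $G$ indexed by $U$. We write $\ell(U)=\sum_{i\in U}\ell_i$ and $\ell_{\min}=\min_i\ell_i$. Assumption \ref{as:p} is in force except in Theorem \ref{thm:linear} and its proof. It gives $\ell_{\min}\to\infty$ and $k\le H/\ell_{\min}=o(H)$. Since $H^2\le kV$, it also gives $k\to\infty$.

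\subsection{Model of the signal}
The random set $S\subseteq\{1,\dots,n\}$ contains each index $i$ independently with probability $p_i$. Indices with $p_i=0$ can be left unmeasured, so we take $p_i>0$. A \emph{signal law} is any joint distribution of $(S,x)$, $x\in\R^n$, in which $S$ has this distribution. Nothing is assumed about the entries of $x$, on or off $S$. We call $x_{S^c}$ the \emph{tail}.

\subsection{Stable recovery schemes}
A \emph{scheme} consists of a random matrix $A\in\R^{m\times n}$ and a decoder that computes $\hat x$ from $Ax$. Both may depend on the $p_i$ and on shared randomness independent of $(S,x)$. For a given $C>1$, the probability of failure is
\[
 P_e=\sup_{\text{signal laws}}\PP\bigl(\|\hat x-x\|>C\|x_{S^c}\|\bigr).
\]
When the tail vanishes, success means exact recovery.

\subsection{Problem statement}
We ask two questions.
\begin{itemize}
\item What is the least $m$ for which some scheme has $P_e\to0$?
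\item Does an efficient decoder need more measurements than this?
\end{itemize}
The function $(e^b-1)/b=\int_0^1e^{bs}\,ds$ increases from $1$ to $\infty$ on $b>0$. Hence there is a unique $\beta=\beta(C)>0$ with
\begin{equation}\label{eq:beta}
 \frac{e^\beta-1}{\beta}=C^2 .
\end{equation}

\begin{thm}\label{thm:main}
Let Assumption \ref{as:p} hold, and fix $C>1$ and $\eta\in(0,1)$.
\begin{itemize}
\item[(a)] There are schemes with $m=\lceil(1+\eta)2H/\beta\rceil$ and $P_e\to0$. The estimate is the limit of an iteration that takes $O(mn)$ arithmetic operations per step. With probability $1-o(1)$, uniformly over signal laws, the estimate $x^T$ after $T$ steps satisfies
\begin{equation}\label{eq:rate}
 \|x^T-x\|\le C\|x_{S^c}\|+Kq^T\|x\|\qquad\text{for all }T\ge0,
\end{equation}
where $K$ and $q<1$ depend only on $C$ and $\eta$.
\item[(b)] Every sequence of schemes with $m\le(1-\eta)2H/\beta$ has $\liminf P_e>0$.
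\end{itemize}
\end{thm}

\begin{cor}\label{cor:classical}
Let $k\to\infty$, $k/n\to0$, and fix $C>1$. To ensure (\ref{eq:l2l2}) for each $x\in\R^n$, with a failure probability that tends to zero uniformly in $x$,
\[
 m=\Bigl(\frac{2}{\beta(C)}+o(1)\Bigr)k\log\frac nk
\]
non-adaptive linear measurements are necessary and sufficient.
\end{cor}

The next theorem concerns linear sparsity. For the shape functions of \cite{MP}, $\delta=\int_0^1p(u)\,du$.

\begin{thm}\label{thm:linear}
Suppose that $k/n\to\delta\in(0,1)$. For every $\alpha\in(\delta,1)$ there are constants $c,K_0>0$ and schemes with $m\le\alpha n$ whose decoder solves a bounded number of weighted $\ell_1$-minimization problems, and such that for large $n$ and every signal law,
\[
 \PP\bigl(\|\hat x-x\|\le K_0\|x_{S^c}\|_1/\sqrt n\bigr)\ge1-e^{-cn}.
\]
If $m\le\alpha n$ with $\alpha<\delta$, then $P_e\to1$ for every scheme and every $C$.
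\end{thm}

\section{Analysis of Weighted Measurements}\label{sec:upper}
In this section $m=\lceil(1+\eta)2H/\beta\rceil$, $n$ is large, and implied constants depend only on $C$ and $\eta$. Put $L=V^{1/4}H^{1/2}$, so that $L=o(H)$ and $V/L^2\to0$. Call $S$ \emph{typical} if $|\ell(S)-H|\le L$ and $\ell_i\le L$ for all $i\in S$. We prove the following.

\begin{thm}\label{thm:fixed}
For each typical $S$ and each $x\in\R^n$, the scheme described below satisfies (\ref{eq:rate}) with probability $1-o(1)$, uniformly in $S$ and $x$.
\end{thm}

Entries with $\ell_i>L$ are not measured and are estimated by zero. They lie outside a typical $S$, so they add equally to the squared error and to the squared tail. Since $C>1$, we may discard them. The numbers $k$, $H$ and $\ell_{\min}$ keep their original values.

\subsection{Choosing the weights}
Fix $b\in(0,\beta)$ close to $\beta$, a small $\mu>0$, and then $\kappa>1$, so that
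\[
 q_0^2:=\frac{(1+2\mu)^2\beta}{(1+\eta)b}<1,\qquad C_0^2:=\kappa\,\frac{e^b-1}{b}<C^2 .
\]
Fix $q$ with $\max(q_0,1/2)<q<1$. Let the $u_i$ be independent copies of $u=\kappa e^{b\upsilon}-1$, where $\upsilon$ is uniform on $[0,1]$. The variable $u$ is bounded above and bounded away from zero, and its density on its support is $1/(b(1+u))$. Therefore
\begin{equation}\label{eq:weights}
 \E(1+u)=C_0^2,\qquad \E\bigl[(1+u)\mathbf 1_{\{u\le s\}}\bigr]\le s/b\quad\text{for all }s\ge0 .
\end{equation}
Because the second bound is linear in $s$, the amplitudes of the signal will cancel from the analysis.

Let $G$ have independent $N(0,1/m)$ entries, and take $A=G\,\mathrm{diag}(\sqrt{u_i})$. Then $y=G\theta$, where $\theta_i=\sqrt{u_i}\,x_i$.

\subsection{The decoder}
If $y=0$, return zero. Otherwise let $\sigma_0$ be the least element of $\{q^j:j\in\mathbb Z\}$ that is at least $\|y\|$. Put $\sigma_t=q^t\sigma_0$ and $\theta^0=0$. Step $t=0,1,\dots$ is as follows.
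\begin{itemize}
\item[(i)] Compute $z=\theta^t+G^T(y-G\theta^t)$. Set $\theta'_i=z_i$ if $|z_i|>(1+\mu)\sigma_t\sqrt{2\ell_i/m}$, and $\theta'_i=0$ otherwise.
\item[(ii)] If $\|\theta'-\theta^t\|>2\sigma_t/(1-q)$, halt with $\theta^t$. Otherwise set $\theta^{t+1}=\theta'$.
\item[(iii)] If $\|y-G\theta^{t+1}\|>\sigma_{t+1}$, halt with $\theta^{t+1}$.
\end{itemize}
After halting, the iterates stay constant. The estimates are $x^t_i=\theta^t_i/\sqrt{u_i}$. By (ii) they converge, and $\hat x$ is their limit.

\subsection{Two probabilistic estimates}
Fix a typical $S$ and a vector $x$, and put
\[
 \tau=\|x_{S^c}\|,\qquad \omega=\max\bigl(\ell_{\min}^{-1/5},\sqrt{L/m}\bigr)=o(1).
\]
For the analysis only, we enlarge $S$ twice:
\[
 S^+=S\cup\{i:x_i^2>\omega\tau^2\},\qquad R=S^+\cup\{i:x_i^2>\tau^2/(\omega^2m)\}.
\]
The first enlargement adds at most $1/\omega$ indices, and the second at most $\omega^2m$. Also $|U|\le\omega^5\ell(U)$ for every set $U$, and $1\le k=O(\omega^5m)$. Hence
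\begin{equation}\label{eq:sizes}
 \ell(S^+)\le H+L+L/\omega=(1+o(1))H,\qquad |R|+k+1=O(\omega^2m).
\end{equation}
The entries of $S^+$ that may be missed at scale $\sigma$ form the set
\[
 M(\sigma)=\bigl\{i\in S^+:|\theta_i|\le(1+2\mu)\sigma\sqrt{2\ell_i/m}\bigr\}.
\]

\begin{lem}\label{lem:weights}
With probability $1-o(1)$,
\[
 \sum_{i\notin S^+}(1+u_i)x_i^2\le C^2\tau^2,\qquad
 \sum_{i\in M(\sigma)}(1+u_i)x_i^2\le(q_0^2+o(1))\sigma^2,
\]
where the second bound holds uniformly over $\sigma\in\{q^j:j\in\mathbb Z\}$.
\end{lem}

Write $\Delta=G^TG-I$. For $U\subseteq R^c$, let $E_U$ be the span of $\theta$ and of all vectors supported on $R\cup U$.

\begin{lem}\label{lem:gauss}
With probability at least $1-3e^{-k}$, every $U\subseteq R^c$ with $\ell(U)\le3\omega m$ satisfies
\begin{align}
 |\langle v,\Delta v'\rangle|&\le O(\sqrt\omega)\|v\|\|v'\| &&\text{for all }v,v'\in E_U,\label{eq:rip}\\
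 \|G_U^TGv\|&\le\bigl(\sqrt{2\ell(U)/m}+O(\omega)\bigr)\|Gv\| &&\text{for all }v\in E_U\text{ with }v_U=0.\label{eq:cross}
\end{align}
\end{lem}

Both lemmas are proved in Appendix \ref{app:lemmas}. For the rest of this section we assume their conclusions.

\subsection{Analysis of one step}
Let $U_t=\supp(\theta^t)\setminus R$. Call step $t$ \emph{regular} if the decoder reaches it without halting and
\[
 \ell(U_t)\le\omega m,\qquad \|\theta^t_{U_t}\|\le3\sqrt\omega\,\sigma_t .
\]
Step $0$ is regular. At a regular step $\|y-G\theta^t\|\le\sigma_t$ and $\theta-\theta^t\in E_{U_t}$, so (\ref{eq:rip}) gives
\begin{equation}\label{eq:regular}
 \|\theta-\theta^t\|\le(1+o(1))\sigma_t .
\end{equation}

\begin{lem}\label{lem:step}
Suppose that step $t$ is regular and $\sigma_t\ge\omega\tau$. Then either step $t+1$ is regular, or the decoder halts in (iii) with $\|x^{t+1}-x\|\le C\tau$.
\end{lem}
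\begin{proof}
Write $\sigma=\sigma_t$, $h=\theta-\theta^t$ and $U'=\supp(\theta')\setminus R$. Note that $z=\theta+\Delta h$.

\emph{Selections outside $R$.} Let $U\subseteq R^c$ with $\ell(U)\le2\omega m$. Then $|U|\le2\omega^6m$, and the definition of $R$ gives $\|\theta_U\|=O(\omega^2)\tau=O(\omega)\sigma$. Split $h=h'+h''$ with
\[
 h'=\theta-\theta_U-\theta^t_R,\qquad h''=\theta_U-\theta^t_{U_t}.
\]
The vector $h''$ is supported on $U\cup U_t$ and has norm $O(\sqrt\omega)\sigma$. By (\ref{eq:rip}), $\|(\Delta h'')_U\|=O(\omega)\sigma$ and $\|Gh'\|\le\|Gh\|+\|Gh''\|\le(1+O(\sqrt\omega))\sigma$. The vector $h'$ lies in $E_U$ and vanishes on $U$, so (\ref{eq:cross}) bounds $\|(\Delta h')_U\|=\|G_U^TGh'\|$. Together these give
\begin{equation}\label{eq:zU}
 \|z_U\|\le\bigl(\sqrt{2\ell(U)/m}+O(\omega)\bigr)\sigma .
\end{equation}
Suppose that $\ell(U')>\omega m$. Since each $\ell_i\le L\le\omega m$, some $U\subseteq U'$ has $\omega m<\ell(U)\le2\omega m$. Rule (i) gives $\|z_U\|>(1+\mu)\sigma\sqrt{2\ell(U)/m}$. Comparison with (\ref{eq:zU}) gives $\mu\sqrt{2\omega}\le O(\omega)$, which is false for large $n$. Hence $\ell(U')\le\omega m$. Taking $U=U'$ in (\ref{eq:zU}) now gives $\|\theta'_{U'}\|\le\frac32\sqrt\omega\,\sigma\le3\sqrt\omega\,\sigma_{t+1}$. So step $t+1$ is regular unless the decoder halts. Moreover, for $F=R\cup U_t\cup U'$, (\ref{eq:rip}) and (\ref{eq:regular}) give
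\begin{equation}\label{eq:small}
 \|(\Delta h)_F\|=O(\sqrt\omega)\sigma .
\end{equation}

\emph{The decoder does not halt in (ii).} If $\theta^t_i\ne0$ and $\theta'_i=0$, then $|z_i|\le q|\theta_i^t|$, because $|\theta^t_i|$ exceeded the previous threshold. If $\theta'_i\neq0$, then $\theta'_i=z_i$. In all cases $|\theta'_i-\theta^t_i|\le|z_i-\theta^t_i|/(1-q)$. Since $z-\theta^t=h+\Delta h$ and both iterates are supported on $F$, we get $\|\theta'-\theta^t\|\le(1+o(1))\sigma/(1-q)$.

\emph{The error.} If $\theta'_i\ne0$, then $|\theta'_i-\theta_i|=|(\Delta h)_i|$. If $\theta'_i=0$ and $i\in S^+\setminus M(\sigma)$, then $|z_i|\le\frac{1+\mu}{1+2\mu}|\theta_i|$, so $|\theta_i|\le(2+1/\mu)|(\Delta h)_i|$. By (\ref{eq:small}), these two kinds of indices contribute $o(\sigma^2)$ to the squared errors in both $\theta$ and $x$. Every other index is estimated by zero, and lies in $M(\sigma)$ or outside $S^+$. Lemma \ref{lem:weights} therefore gives
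\begin{equation}\label{eq:key}
 \|\theta^{t+1}-\theta\|^2+\|x^{t+1}-x\|^2=\sum_i(1+u_i)(x_i^{t+1}-x_i)^2\le(q_0^2+o(1))\sigma^2+C^2\tau^2 .
\end{equation}
If the decoder halts in (iii), then $\|\theta^{t+1}-\theta\|^2\ge(q^2-o(1))\sigma^2$ by (\ref{eq:rip}). As $q>q_0$, (\ref{eq:key}) leaves $\|x^{t+1}-x\|\le C\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fixed}]
By Lemma \ref{lem:step}, the steps remain regular until the decoder halts with error at most $C\tau$ or reaches a regular step with $\sigma_t<\omega\tau$. In the latter case, (ii) keeps all later iterates within $2\sigma_t/(1-q)^2$ of $\theta^t$. By (\ref{eq:regular}), all later estimates then have error $O(\omega)\tau\le C\tau$. At any regular step $T$, the error is $O(\sigma_T)=O(q^T\|x\|)$, since $\sigma_0\le\|G\theta\|/q=O(\|x\|)$. This proves (\ref{eq:rate}).
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:lower}
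The variable $\ell(S)$ has mean $H$ and variance at most $V$, and $\sum_{i:\ell_i>L}p_i\le V/L^2$. Thus $S$ is typical with probability at least $1-2V/L^2\to1$, and part (a) follows from Theorem \ref{thm:fixed}.

For part (b), suppose that $P_e\to0$ along a subsequence, to which we pass. In this section put $b=\beta/(1-\eta)$ and $\gamma=C^2-1$. By adding rows we may take $m=\lceil2H/b\rceil$. We will show that $(e^b-1)/b\le C^2$, contradicting $b>\beta$.

\subsection{A family of signal laws}
Let $\xi_i=\pm\sqrt{\ell_i}$ for $i\in S$, with independent uniform signs, and $\xi_i=0$ otherwise. Its covariance is $D=\mathrm{diag}(p_i\ell_i)$, with $\mathrm{tr}\,D=H$ and $\|D\|\to0$. For an independent $\zeta\sim N(0,D)$ and a noise level $N>0$, consider
\begin{equation}\label{eq:law}
 x=\xi+\sqrt N\zeta .
\end{equation}
Since $H\le n\|D\|$, we have $m<n$. Given $A$, choose $B\in\R^{m\times n}$ whose row space contains that of $A$ and such that $BDB^T=I$. Then $Bx$ determines $Ax$, the vector $B\xi$ has covariance $I$, and $B\zeta$ is standard Gaussian.

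Almost all of the tail is invisible to the decoder, which leaves only part of the permitted error for $\xi$.

\begin{lem}\label{lem:tail}
If $m=O(H)$ and $P_e\to0$, then for each fixed $N$, under (\ref{eq:law}), $\|\hat x-\xi\|^2\le(\gamma N+o(1))H$ with probability $1-o(1)$.
\end{lem}
\begin{proof}
Condition on the randomness of the scheme. Put $\zeta'=DB^TB\zeta$ and $\zeta''=\zeta-\zeta'$. The vector $\zeta''$ is independent of $(\xi,B\zeta)$ and has covariance at most $D$. We have $\E\|\zeta'\|^2\le m\|D\|=o(H)$ and $\mathrm{Var}\|\zeta\|^2\le2H\|D\|$. So with probability $1-o(1)$, uniformly in $B$, $\|\zeta'\|^2=o(H)$, and both $\|\zeta\|^2$ and $\|\zeta''\|^2$ equal $(1+o(1))H$.

The vector $v=\hat x-\xi-\sqrt N\zeta'$ is independent of $\zeta''$. By Chebyshev's inequality, $|\langle v,\zeta''\rangle|\le\|v\|$ with probability at least $1-\|D\|$. When these events hold and the scheme succeeds,
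\[
 \|v\|^2-2\sqrt N\|v\|+(N-o(1))H\le\|\hat x-x\|^2\le(C^2N+o(1))H .
\]
Hence $\|v\|^2\le(\gamma N+o(1))H$, and the claim follows.
\end{proof}

\subsection{Messages decodable at each noise level}
Fix an integer $J\ge2$ and put $\nu=1/(\gamma J)$. We use the noise levels $N=j\nu$, $1\le j\le J$. By averaging, we can fix the randomness of the scheme so that the conclusion of Lemma \ref{lem:tail} holds at each of these levels. Realize the corresponding observations as
\[
 Y_j=B\xi+\sqrt\nu\,(Z_1+\dots+Z_j),
\]
where the $Z_j$ are independent standard Gaussian vectors in $\R^m$. We write $\Ent$ for Shannon entropy.

\begin{lem}\label{lem:messages}
There are sets $T_j\subseteq S$, $2\le j\le J$, which are functions of $\xi$ alone, such that
\[
 \Ent(T_j)\ge(1-j/J-o(1))H,\qquad \Ent(T_j\mid Y_{j-1})=o(H).
\]
\end{lem}
\begin{proof}
Let $\hat x$ be the estimate computed from $Y_j$, and put $\Lambda_j=\{i:\hat x_i^2\ge\sqrt{\ell_i}\}$. Replace $\Lambda_j$ by the empty set if it has more than $s=9H/\sqrt{\ell_{\min}}=o(H)$ elements. If $S$ is typical and the bound of Lemma \ref{lem:tail} holds, then $\|\hat x\|^2\le9H$, so no replacement occurs. Each $i\in S\setminus\Lambda_j$ then has $|\hat x_i-\xi_i|\ge\ell_i^{1/2}-\ell_i^{1/4}$. Therefore, with probability $1-o(1)$,
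\begin{equation}\label{eq:missed}
 \ell(S\setminus\Lambda_j)\le(j/J+o(1))H .
\end{equation}

Call $\xi$ good if $S$ is typical and (\ref{eq:missed}) has conditional probability at least $1/2$ given $\xi$. Then $\xi$ is good with probability $1-o(1)$. The set $S\cap\Lambda_j$ takes at most $2^{|S|}$ values. So for good $\xi$ we can choose $T_j\subseteq S$ with $\ell(T_j)\ge(1-j/J-o(1))H$ and
\begin{equation}\label{eq:popular}
 \PP(T_j\subseteq\Lambda_j\mid\xi)\ge2^{-|S|-1}.
\end{equation}
For other $\xi$ take $T_j=\emptyset$, which also satisfies (\ref{eq:popular}). For every set $T$ we have $\PP(T_j=T)\le\PP(T\subseteq S)=e^{-\ell(T)}$. Hence $\Ent(T_j)\ge\E\,\ell(T_j)$, which proves the first claim.

For the second we use Borell's reverse hypercontractive inequality \cite{Bor}, with exponents $0$ and $1-\rho^2$. It states that if $Z,Z'$ are standard Gaussian vectors with correlation $\rho\in[0,1)$, then every Borel set $E$ satisfies
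\[
 \E\log\PP(Z'\in E\mid Z)\ge\frac{\log\PP(Z'\in E)}{1-\rho^2}.
\]
Define $f(T,y)=\PP(T\subseteq\Lambda_j\mid Y_{j-1}=y)$. This is a probability over $Z_j$ alone, so conditioning on $\xi$ does not change it. The normalized noises in $Y_{j-1}$ and $Y_j$ have $1-\rho^2=1/j$. Applying Borell's inequality conditionally on $\xi$, and using (\ref{eq:popular}), we obtain
\[
 -\E\log f(T_j,Y_{j-1})\le j(k+1)\log2 .
\]
Also $\sum_Tf(T,y)\le2^s$ for every $y$. Gibbs' inequality for the sub-probability $2^{-s}f(\cdot,y)$ gives $\Ent(T_j\mid Y_{j-1})\le(s+j(k+1))\log2=o(H)$.
\end{proof}

\subsection{The broadcast inequality}
Let $W_j=(T_j,\dots,T_J)$, and let $W_{J+1}$ be constant. With $\mathsf h$ denoting differential entropy, define the conditional entropy power
\[
 \mathcal N(Y\mid W)=\frac1{2\pi e}\exp\Bigl(\frac2m\,\mathsf h(Y\mid W)\Bigr).
\]
The conditional entropy power inequality \cite{Berg} states that $\mathcal N(Y+\sqrt\nu Z\mid W)\ge\mathcal N(Y\mid W)+\nu$ when $Z$ is standard Gaussian and independent of $(Y,W)$.

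Put $a_j=\mathcal N(Y_j\mid W_{j+1})$. Conditioning further on $\xi$ shows that $a_1\ge\nu$. Since $Y_J$ has covariance $(1+1/\gamma)I$, we have $a_J\le1+1/\gamma$. For $2\le j\le J$, Lemma \ref{lem:messages} gives
\[
 \mathsf h(Y_{j-1}\mid W_{j+1})-\mathsf h(Y_{j-1}\mid W_j)=I(T_j;Y_{j-1}\mid W_{j+1})\ge\Ent(W_j)-\Ent(W_{j+1})-o(H).
\]
The entropy power inequality now yields
\[
 a_j\ge\nu+a_{j-1}\exp\Bigl(\frac2m\bigl[\Ent(W_j)-\Ent(W_{j+1})\bigr]-o(1)\Bigr).
\]
We iterate this bound. By Lemma \ref{lem:messages}, $\Ent(W_{j+1})\ge(1-(j+1)/J-o(1))H$, which is trivial for $j=J$. Since $2H/m\to b$,
\[
 1+\frac1\gamma\ge(1-o(1))\,\nu\sum_{j=1}^Je^{2\Ent(W_{j+1})/m}\ge\frac{1-o(1)}{\gamma J}\sum_{j=1}^Je^{b(1-(j+1)/J)} .
\]
Multiply by $\gamma$, let $n\to\infty$, and then let $J\to\infty$. We obtain $C^2\ge\int_0^1e^{bs}\,ds=(e^b-1)/b$. This contradiction proves Theorem \ref{thm:main}. \qed

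\begin{proof}[Proof of Corollary \ref{cor:classical}]
For $p_i=k/n$, every set of size $k$ is typical. Apply Theorem \ref{thm:fixed} to the set of the $k$ largest entries of $x$. Conversely, take $p_i=(k-k^{2/3})/n$. Then $|S|\le k$ with probability $1-o(1)$, so a scheme satisfying (\ref{eq:l2l2}) has $P_e\to0$, and Theorem \ref{thm:main}(b) applies. In both cases $H=(1+o(1))k\log(n/k)$, and $\eta$ is arbitrary.
\end{proof}

\section{Weighted $\ell_1$-minimization at Linear Sparsity}\label{sec:linear}
We now prove Theorem \ref{thm:linear}. Suppose first that $\alpha<\delta$, and take independent Gaussian entries on $S$ with zero tail. With probability $1-o(1)$ we have $|S|>m$. The conditional law of $x$ given $(A,S,Ax)$ then has no atoms, so exact recovery fails almost surely.

For $\alpha>\delta$ we use iterative support detection, which is known to work well on rapidly decaying signals \cite{WY}. The column weights will make every signal decay rapidly. Fix $\delta<\alpha_1<\alpha_2<\alpha$. Each event below fails with probability exponentially small in $n$. In particular, we may condition on $(S,x)$ with $|S|\le\alpha_1n$.

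\subsection{The matrix}
Let $G$ be a standard Gaussian matrix with $\lfloor\alpha_2n\rfloor$ rows. For some constant $K$,
\begin{equation}\label{eq:kashin}
 \|h\|\le K\|h_{S^c}\|_1/\sqrt n\qquad\text{for all }h\in\ker G .
\end{equation}
To see this, consider unit vectors with $\|h_{S^c}\|_1\le\sqrt n/K$. For any $g\in\R^n$ and $a>0$ they satisfy
\[
 \langle g,h\rangle\le\|g_S\|+\Bigl(\sum_i(|g_i|-a)_+^2\Bigr)^{1/2}+a\sqrt n/K .
\]
Choosing $a$ and then $K$ large makes their Gaussian width at most $\sqrt{\alpha'n}$ for some $\alpha'<\alpha_2$. By Gordon's theorem \cite{Gor}, $\ker G$ meets a subset of the sphere with this width only with exponentially small probability.

Put $s=\lfloor n/(64K^2)\rfloor$, and fix an integer $J$ with $J\ge4n/s$ for all large $n$. Let $\theta_i=32^{-j_i}x_i$, with independent $j_i$ uniform on $\{1,\dots,J\}$, and measure $y=G\theta$. The remaining rows form an independent Gaussian matrix $G'$, applied directly to $x$.

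A given $|\theta_i|$ lies in a given interval $[32^j,32^{j+1})$ with probability at most $1/J$, and at most $nJ$ such intervals can be occupied. By Hoeffding's inequality, each contains at most $s/2$ of these magnitudes. Let $b_1\ge b_2\ge\cdots$ be the magnitudes of $\theta$ on $S$, followed by zeros. Any interval $[a,32a]$ with $a>0$ contains at most $s$ of them, so
\begin{equation}\label{eq:decay}
 b_{j+s}\le b_j/32\qquad\text{for all }j .
\end{equation}

\subsection{The decoder and its analysis}
Start with $T_0=\emptyset$. For $0\le t\le n/s$, let $\theta^t$ solve the weighted $\ell_1$ problem
\[
 \min\ \sum_{i\notin T_t}|v_i|\qquad\text{subject to}\quad Gv=y .
\]
For $t\ge1$, $T_t$ is the set of indices of the $ts$ largest entries of $\theta^{t-1}$ in absolute value.

Let $R_t$ index the $\min(ts,|S|)$ largest entries of $\theta$ on $S$. Suppose that
\begin{equation}\label{eq:inv}
 |T_t\setminus R_t|=|R_t\setminus T_t|\le2s,
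\end{equation}
as is true for $t=0$. Put $h=\theta^t-\theta$ and $F=T_t\cup R_{t+2}$. Optimality gives $\|h_{F^c}\|_1\le\|h_{R_{t+2}\setminus T_t}\|_1+2\|\theta_{F^c}\|_1$. Since $|R_{t+2}\setminus T_t|\le4s$ and $|F\setminus S|\le2s$,
\[
 \|h_{S^c}\|_1\le4\sqrt s\,\|h\|+2\|\theta_{R_{t+2}^c}\|_1 .
\]
Write $a=b_{(t+2)s+1}$. By (\ref{eq:kashin}), (\ref{eq:decay}) and the choice of $s$,
\[
 \|h\|\le\frac{4K}{\sqrt n}\|\theta_{R_{t+2}^c}\|_1\le\frac{4K}{\sqrt n}\bigl(2sa+\|\theta_{S^c}\|_1\bigr).
\]
If $\|\theta_{S^c}\|_1\ge sa$, this gives
\begin{equation}\label{eq:goodcand}
 \|\theta^t-\theta\|\le12K\|\theta_{S^c}\|_1/\sqrt n .
\end{equation}
Otherwise $a>0$, $\|\theta_{R_{t+2}^c}\|_1\le3sa$ and $\|h\|\le\frac32a\sqrt s$. At most $s/16$ indices then have $|h_i|\ge8a$, and at most $3s/8$ indices outside $R_{t+2}$ have $|\theta_i|\ge8a$. On $R_{t+1}$ we have $|\theta_i|\ge32a$. So $Q=\{i:|\theta^t_i|\ge16a\}$ satisfies $|R_{t+1}\setminus Q|\le s$ and $|Q\setminus R_{t+1}|\le2s$. The set $T_{t+1}$ has the same size as $R_{t+1}$, and it either contains $Q$ or is contained in $Q$. Thus (\ref{eq:inv}) holds for $t+1$.

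Since $a=0$ once $(t+2)s\ge|S|$, some iterate satisfies (\ref{eq:goodcand}). Form the candidates $x^t_i=32^{j_i}\theta^t_i$, and return the one that minimizes $\|G'x^t-G'x\|$. The candidates are bounded in number and independent of $G'$. By concentration of the chi-square distribution, the error of the selected one is at most twice the smallest error. This proves Theorem \ref{thm:linear} with $K_0=24K\cdot32^J$. \qed

\section{Comparison and Numerical Values}\label{sec:num}
The optimum in Theorem \ref{thm:main} is out of reach of the usual Gaussian ensemble. The reason is the all-or-nothing phenomenon of Reeves, Xu and Zadik \cite{RXZ}: below a critical signal strength, such a matrix allows no fixed fraction of the signal to be decoded. Appendix \ref{app:iid} proves the form needed here.

\begin{prop}\label{prop:iid}
Under Assumption \ref{as:p}, fix $C>1$ and $\eta\in(0,1)$. If $A$ has i.i.d.\ standard Gaussian entries and $m\le(1-\eta)H/\log C$, then $\liminf P_e>0$ for every decoder.
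\end{prop}

By (\ref{eq:beta}), $C^2<e^\beta$, so $2/\beta<1/\log C$ for every $C>1$. As $C\to1$ we have $\beta\sim4(C-1)$, and the ratio of the two constants tends to $2$. Table \ref{tab} lists values of both formulas. The $2k\log(n/k)$ Gaussian measurements that $\ell_1$-minimization needs for exactly sparse signals correspond to $\beta=1$. With that many measurements, the weighted scheme attains every factor $C>\sqrt{e-1}\approx1.311$.

\begin{table}[h]
\caption{Measurements per unit of $H$}\label{tab}
\centering
\begin{tabular}{|l||c|c|c|c|c|c|}
\hline
$\beta$ & 0.2 & 0.5 & 1 & 2 & 4 & 8\\ \hline
approximation factor $C$ & 1.052 & 1.139 & 1.311 & 1.787 & 3.661 & 19.30\\ \hline
optimum over all schemes, $2/\beta$ & 10 & 4 & 2 & 1 & 0.5 & 0.25\\ \hline
lower bound for i.i.d.\ Gaussian, $1/\log C$ & 19.67 & 7.68 & 3.69 & 1.72 & 0.77 & 0.34\\ \hline
\end{tabular}
\end{table}

\section{Conclusion}\label{sec:concl}
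For sparse independent priors, the cost of stable recovery depends to leading order only on the entropy of the support and on the approximation factor. We found this cost and showed that efficient decoding adds nothing to it, provided that weights are used in the measurements as well as in the decoder. At linear sparsity, column weights bring repeated weighted $\ell_1$-minimization down to the threshold $\int_0^1p(u)\,du$.

The results are asymptotic, and we have not optimized the error terms. Three questions remain open: the best factor $C$ at a fixed linear sparsity, the leading constant when a fixed positive failure probability is allowed, and the extension to strongly correlated supports.

\appendices
\section{Proof of Lemmas \ref{lem:weights} and \ref{lem:gauss}}\label{app:lemmas}
\subsection{Proof of Lemma \ref{lem:weights}}
The first sum has mean at most $C_0^2\tau^2$. Its variance is $O(\omega\tau^4)$, because $x_i^2\le\omega\tau^2$ outside $S^+$. Since $C_0<C$, Chebyshev's inequality gives the first claim, which is trivial when $\tau=0$.

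For $i\in S^+$ put $X_i(\sigma)=\sigma^{-2}(1+u_i)x_i^2\mathbf 1_{\{i\in M(\sigma)\}}$. If $x_i\ne0$, the event $i\in M(\sigma)$ is $u_i\le2(1+2\mu)^2\sigma^2\ell_i/(mx_i^2)$. By (\ref{eq:weights}) and (\ref{eq:sizes}),
\[
 \sum_{i\in S^+}\E X_i(\sigma)\le\frac{2(1+2\mu)^2\ell(S^+)}{bm}\le q_0^2+o(1).
\]
Since $u_i\ge\kappa-1$, we always have $X_i(\sigma)=O(\ell_i/m)$. As $\sigma$ increases through the grid, the non-zero values of $X_i(\sigma)$ decrease geometrically. Hence $\sum_\sigma X_i(\sigma)^2=O(\ell_i^2/m^2)$. By independence of the $u_i$,
\[
 \sum_\sigma\mathrm{Var}\Bigl(\sum_{i\in S^+}X_i(\sigma)\Bigr)=O\bigl(L\,\ell(S^+)/m^2\bigr)=O(\omega^2).
\]
The probability that the sum exceeds its mean by $\sqrt\omega$ at some grid point is therefore $O(\omega)$. \qed

\subsection{Proof of Lemma \ref{lem:gauss}}
For an $a\times a'$ standard Gaussian matrix, the largest singular value exceeds $\sqrt a+\sqrt{a'}+t$ with probability at most $e^{-t^2/2}$. If $a\ge a'$, the smallest falls below $\sqrt a-\sqrt{a'}-t$ with at most the same probability \cite{DS}.

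Condition on the weights, so that $\theta$ is fixed, and take $t_U=\sqrt{2\ell(U)+4k}$. By (\ref{eq:sizes}), $\dim E_U=O(\omega^2m)$ and $t_U/\sqrt m\le\sqrt{2\ell(U)/m}+O(\omega)$. The two singular value bounds for $G$ restricted to $E_U$ give (\ref{eq:rip}).

Let $P$ be the orthogonal projection onto $\{Gv:v\in E_U,\ v_U=0\}$. It is independent of $G_U$, and both its rank and $|U|$ are $O(\omega^2m)$. The bound on the largest singular value gives $\|PG_U\|\le t_U/\sqrt m+O(\omega)$, which is (\ref{eq:cross}). The total probability of failure is at most
\[
 3\sum_Ue^{-\ell(U)-2k}\le3e^{-2k}\prod_i(1+p_i)\le3e^{-k}.
\]
This proves the lemma. \qed

\section{Proof of Proposition \ref{prop:iid}}\label{app:iid}
Suppose that $P_e\to0$ along a subsequence. After rescaling and adding rows, $A$ has $N(0,1/H)$ entries and $m=\lceil2H/b\rceil$, where $b>\log(1+\gamma)$ and $\gamma=C^2-1$. Choose $0<N_0<N<1/\gamma$ with $b>\log(1+1/N_0)$, and use the law (\ref{eq:law}). Project $\hat x$ onto the ball of radius $3\sqrt H$. Since $\E\|\xi\|^4\le H^2+V$, Lemma \ref{lem:tail} gives
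\begin{equation}\label{eq:mse}
 \E\|\hat x-\xi\|^2\le(\gamma N+o(1))H .
\end{equation}

For a unit vector $v$, Bernstein's inequality shows that $v^TADA^Tv$ deviates from $1$ by a fixed amount with probability at most $2e^{-cH/\|D\|}$. A net of size $9^m$ then gives $\|ADA^T-I\|\to0$ in probability. So with probability $1-o(1)$, the observation $Ax$ can be simulated by adding Gaussian noise to $Y=A\xi+\sqrt{N_0}Z$, with $Z$ standard Gaussian.

Let $\xi'$, with support $S'$, be a sample from the posterior of $\xi$ given $(A,Y)$. Every estimator based on $(A,Y)$ has mean square error at least $H-\E\langle\xi,\xi'\rangle\ge H-\E\,\ell(S\cap S')$. To contradict (\ref{eq:mse}), it suffices to show that $\PP(\ell(S\cap S')\ge aH)\to0$ for each $a\in(0,1)$.

Let $\phi_v$ be the density of $N(0,vI_m)$. The posterior probability of this event is
\begin{equation}\label{eq:posterior}
 \frac1{f(Y\mid A)}\sum_{\xi':\,\ell(S\cap S')\ge aH}\PP(\xi')\,\phi_{N_0}(Y-A\xi'),
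\end{equation}
where $f$ is the conditional density of $Y$. The event $f(Y\mid A)<e^{-\sqrt H}\phi_{1+N_0}(Y)$ has probability at most $e^{-\sqrt H}$, and $\|Y\|^2/m\to1+N_0$ in probability. Hence $f(Y\mid A)\ge e^{-o(H)}(2\pi e(1+N_0))^{-m/2}$ with probability $1-o(1)$.

Next condition on $\xi$, $Z$ and $A_S$. Averaging over the other columns turns $\phi_{N_0}(Y-A\xi')$ into $\phi_v(Y-A\xi'_S)$ for some $v$. This is at most $(2\pi e\|Y-A\xi'_S\|^2/m)^{-m/2}$. For typical $S$ there are $3^{|S|}=e^{o(H)}$ possible values of $\xi'_S$. A value with $\ell(S\cap S')=rH$ has prior probability at most $e^{-rH}$. By chi-square concentration and a union bound, with probability $1-o(1)$ all these values satisfy $\|Y-A\xi'_S\|^2/m\ge N_0+1-r-o(1)$. Markov's inequality now bounds (\ref{eq:posterior}), with probability $1-o(1)$, by
\[
 \exp\Bigl(H\max_{a\le r\le1}g(r)+o(H)\Bigr),\qquad g(r)=-r+\frac1b\log\frac{1+N_0}{1+N_0-r}.
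\]
The function $g$ is convex, with $g(0)=0$ and $g(1)<0$. The maximum is therefore negative, which completes the proof. \qed

\end{document}
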